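\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\OO{\mathcal O}\def\Tr{\operatorname{Tr}}\def\eps{\varepsilon}
\def\fa{\mathfrak a}\def\fd{\mathfrak d}\def\fg{\mathfrak g}\def\fl{\mathfrak l}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fr{\mathfrak r}\def\EE{\mathbb E}

\begin{document}
\title[Forms over number fields]{On Birch's theorem over number fields in fewer than $2^d$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P55, 11D72, 11G35}
\keywords{Forms in many variables, number fields, Hardy--Littlewood method.}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the zeros of a non-singular form of large degree $d$ in at least $(2-c)^d$ variables over any number field. Neither $c>0$ nor the lower bound on $d$ depends on the field. The Hasse principle and weak approximation follow. This improves Skinner's bound $(d-1)2^d$ by an exponential factor.
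\end{abstract}
\maketitle

\section{Introduction}
The zeros of a non-singular form of degree $d$ in $n$ variables are expected to obey the Hardy--Littlewood asymptotic formula once $n>2d$. The known results for general forms need exponentially many variables. Write $\rho=\rho(F)$ for the codimension in $\mathbb A^n$ of the variety $\nabla F=0$, so that $\rho=n$ when $F$ is non-singular. Birch \cite{Bi} proved the formula over $\mathbb Q$ when
\begin{equation}\label{birch}
\rho>(d-1)2^d .
\end{equation}
He also treated number fields, with a bound that grows with the degree of the field. Skinner \cite{Sk} showed that \eqref{birch} suffices over every number field, and deduced weak approximation.

Over $\mathbb Q$, Browning and Prendiville \cite{BP} used van der Corput differencing to replace the factor $d-1$ by $d-\frac12\sqrt d$. Further refinements are due to Diao and Wurzinger \cite{DW1,DW2}. Over general number fields, Browning and Vishe \cite{BV} handled non-singular cubic forms in ten variables, and Frei and Madritsch \cite{FM} extended Skinner's theorem to forms of differing degrees. We know of no improvement in the literature on the factor $2^d$, which comes from one application of Cauchy's inequality for each unit of degree. Hase-Liu \cite{HL} obtains a quadratic bound over suitable function fields, but his cohomological estimates are not available here.

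We shall lower the base $2$ for all number fields at once. Let $K$ have degree $r$ and ring of integers $\OO$, and put $V=K\otimes_{\mathbb Q}\mathbb R$. Fix a box $\mathfrak B\subset V^n$ of positive volume, in the coordinates given by an integral basis. Fix also $\mu\in\mathbb N$ and $x_0\in\OO^n$. For a form $F\in\OO[x_1,\dots,x_n]$ of degree $d$, set
$$\mathcal N(P)=\#\{x\in\OO^n\cap P\mathfrak B:\ x\equiv x_0\ (\mathrm{mod}\ \mu),\ F(x)=0\}.$$

\begin{thm}\label{main}
There is an absolute constant $d_0$ such that, whenever
\begin{equation}\label{hyp}
d\ge d_0\qquad\text{and}\qquad \rho\ge(2-10^{-6})^d,
\end{equation}
one has
$$\mathcal N(P)=\mathfrak S\,\mathfrak J\,P^{r(n-d)}+O\big(P^{r(n-d)-1/20}\big).$$
The singular series $\mathfrak S$ is positive if $F$ has a non-singular zero congruent to $x_0$ modulo $\mu$ in every $\OO_\fp^n$. The singular integral $\mathfrak J$ is positive if the interior of $\mathfrak B$ contains a zero of $F$ that is non-singular at every infinite place.
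\end{thm}

\begin{thm}\label{hasse}
Under \eqref{hyp}, the smooth locus of the hypersurface $F=0$ in $\mathbb P^{n-1}_K$ satisfies the Hasse principle and weak approximation.
\end{thm}

We have not optimised the constant $10^{-6}$, and $d_0$ is very large. The bound remains far from the expected linear one, and our argument does not cover systems of forms.

Both theorems rest on a Weyl-type estimate. Let $\fd$ be the different of $K$, let $\psi(z)=e^{2\pi i\Tr z}$ for $z\in V$, and put
$$S(\alpha)=P^{-rn}\sum_{\substack{x\in\OO^n\cap P\mathfrak B\\ x\equiv x_0\ (\mathrm{mod}\ \mu)}}\psi(\alpha F(x)).$$
For $z\in V=\prod_{v\mid\infty}K_v$ we write $|z|$ for the \emph{vector} $(|z_v|)_v$. Operations and inequalities on such vectors are componentwise, and a scalar is read as a constant vector. All norms are normalised by an $r$-th root:
$$N(R)=\prod_v R_v^{[K_v:\mathbb R]/r},\qquad N(z)=N(|z|),\qquad N(\fa)=(\OO:\fa)^{1/r}.$$
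For $\gamma\in K$ and $\beta\in V$, define
$$\fq_\gamma=\{z\in\OO:z\gamma\in\fd^{-1}\},\qquad H(\gamma,\beta)=N(\fq_\gamma)\,N\big(\max(1,P^d|\beta|)\big).$$
Finally, let $m$ be the least integer with $m\ge10^{-6}d$ and $m\equiv d\pmod 2$, and put $\ell=3m+5$.

\begin{thm}\label{weyl}
Assume \eqref{hyp}, fix $\eta>0$, and let $\alpha\in V$.
\begin{enumerate}
\item[(i)] If $\alpha$ has no representation $\gamma+\beta$ with $H(\gamma,\beta)\le P^\ell$, then $S(\alpha)\ll P^{-rd-1}$.
\item[(ii)] If $\alpha=\gamma+\beta$ and $P^\eta\le H(\gamma,\beta)\le P^\ell$, then $S(\alpha)\ll H(\gamma,\beta)^{-3r}$.
\end{enumerate}
\end{thm}

For (i) we find a product of $d-m$ algebraic integers, each smaller than $P$, that multiplies $\alpha$ to within about $P^{-m}$ of $\fd^{-1}$. Differencing along its factors then saves $m$ applications of Cauchy's inequality. Differencing along the factors of a modulus was applied to forms by Heath-Brown \cite{HB1}, who also used approximations with smooth denominators for cubic Weyl sums \cite{HB2}. This fails in (ii), since $\fq_\gamma$ may be a large prime. There we shift the variables along a subspace and take a high moment, in the manner of Vinogradov's method for multiple sums \cite{ACK}. The exponents are independent of $K$ because we allow boxes of unequal sizes at the infinite places and measure them only by their norms.

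Section \ref{s2} sets up the differencing, and Section \ref{s3} proves (i). Section \ref{s4} contains the lemmas for the moment argument, which we use in Section \ref{s5} to prove (ii). Theorems \ref{main} and \ref{hasse} are deduced in Section \ref{s6}.

\emph{Notation}. We take $P$ large. Estimates involving $\eps$ hold for every $\eps>0$, whose value may change from line to line. Implied constants may depend on $K,F,\mathfrak B,\mu,\eta$ and $\eps$. A quantity is \emph{negligible} if it is $O(P^{-C})$ for every fixed $C$. A bound on a vector in $V^n$ applies to each coordinate, and $\EE$ denotes an average. We write $\Delta_h\Phi(x)=\Phi(x+h)-\Phi(x)$, and $\partial_h$ for the derivative in the direction $h$. The unit vectors are $e_1,\dots,e_n$. A weight on $V^n$ is \emph{admissible} if it is smooth, is supported in $|x|\ll1$, and has each derivative bounded uniformly in the parameters.

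We assume \eqref{hyp} throughout, and fix
\begin{gather*}
k=4\ell,\qquad \tau=25k,\qquad w=\lfloor d/200\rfloor,\qquad u=\lfloor d/5\rfloor,\qquad D=\lfloor 2d/5\rfloor,\\
M=\binom{w+d}{w},\qquad s=d\binom{w+u}{w}.
\end{gather*}
We have $M\le(201e)^{d/200}\le2^{d/20}$ and $2^{1-10^{-6}}<2-10^{-6}$. So, if $d_0$ is large,
\begin{equation}\label{rho}
\rho\ge\max\big(8d^32^{d-m},\ 14dk2^k,\ 3d^4M^22^{d-u}\big).
\end{equation}
We also have $\tau\le w/10$ and $2\ell+3\le u\le d-2D$. Moreover
\begin{equation}\label{binom}
\binom{w-\tau+D}{D}=\binom{w+u}{w}\prod_{i\le w}\frac{D+i}{u+i}\prod_{w-\tau<i\le w}\frac{i}{D+i}
\ge\binom{w+u}{w}\frac{1.9^w}{100^{w/10}}>s .
\end{equation}

\section{Differencing along ideals}\label{s2}
Every non-zero element $z$ of a fractional ideal $\fa$ satisfies
\begin{equation}\label{norm}
N(z)\ge N(\fa).
\end{equation}
We also need the following standard count.

\begin{lem}\label{count}
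Let $\fa$ be a fractional ideal, let $R$ be a positive vector, and put $X=N(R)/N(\fa)$. A coset of $\fa$ has $O(1+X^r)$ points in any region $|z-z_0|\le R$. The region $|z|\le R$ contains $\gg1+X^r$ points of $\fa$. There is a constant $C_0=C_0(K)\ge 1$ such that this region meets every coset of $\fa$ if $X\ge C_0$.
\end{lem}
\begin{proof}
By the finiteness of the class number and Dirichlet's unit theorem, there is $\nu\in K^\times$ such that $\nu\fa$ lies in a fixed finite set and $|\nu|R\asymp X$. The claims are clear after multiplication by $\nu$.
\end{proof}

The indicator function of the range of summation in $S(\alpha)$ has a Fourier transform of $L^1$-norm $O((\log P)^{rn})$. Hence, for a fixed admissible $\omega_0$ equal to $1$ on $\mathfrak B$,
\begin{equation}\label{smooth}
S(\alpha)\ll P^\eps T(\alpha),\qquad T(\alpha)=\sup_{\xi\in V^n}\Big|P^{-rn}\sum_{x\in\OO^n}\omega_0(x/P)\psi(\alpha F(x)+\xi\cdot x)\Big| .
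\end{equation}

\begin{lem}\label{diff}
Let $\omega$ be admissible, let $\Phi$ be a polynomial over $V$, and let $2\le j\le d$. For $1\le i\le j$, let $\fa_i\subset\OO$ be a non-zero ideal and $R_i$ a positive vector, with $R_i\ll P$ and $N(R_i)\gg N(\fa_i)$. Consider
\begin{equation}\label{range}
x\in\OO^n,\quad |x|\ll P,\qquad h_i\in\fa_i^n,\quad |h_i|\le2R_i .
\end{equation}
Suppose that for each choice of $x,h_1,\dots,h_{j-1}$ there are $b\in V^n$ and a polynomial $E$ of bounded degree and coefficients such that, for all $h_j$,
$$\Delta_{h_1}\cdots\Delta_{h_j}\Phi(x)\equiv b\cdot h_j+E(h_j/R_j)\pmod{\fd^{-1}}.$$
Let $\Pi$ be the proportion of the tuples $(x,h_1,\dots,h_{j-1})$ for which there are $c_1,\dots,c_n\in(\fa_j\fd)^{-1}$ with $|R_j(b-c)|\le P^\eps$. Then, up to a negligible error,
$$\Big|P^{-rn}\sum_x\omega(x/P)\psi(\Phi(x))\Big|^{2^{j-1}}\ll\Pi .$$
\end{lem}
\begin{proof}
Let $f$ be supported in $|x|\ll P$. Averaging over the shifts $h\in\fa_i^n$ with $|h|\le R_i$ and using Cauchy's inequality gives
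$$\Big|P^{-rn}\sum_xf(x)\Big|^2\ll\EE_{h,h'}\Big|P^{-rn}\sum_xf(x+h-h')\overline{f(x)}\Big| .$$
By Lemma \ref{count}, the distribution of $h-h'$ is at most a constant times the uniform distribution on the range for $h_i$ in \eqref{range}. After $j-1$ such steps we have a sum $\sum_xf_*(x)$ with an admissible weight and with phase $\Delta_{h_1}\cdots\Delta_{h_{j-1}}\Phi$.

Choose a smooth $\phi\ge0$ that is supported in $|y|\le2$ and equals $1$ for $|y|\le1$. Shift $x$ by $h_j$, and average with the weight $\phi(h_j/R_j)$. For each $x$, this average is $O(1)$ times
$$\Big(\frac{N(\fa_j)}{N(R_j)}\Big)^{rn}\sum_{h_j\in\fa_j^n}\phi_1(h_j/R_j)\psi(b\cdot h_j)=\sum_{c}\widehat{\phi_1}\big(R_j(c-b)\big),$$
where $\phi_1$ is admissible and we have used Poisson summation. By \eqref{norm}, the points $R_jc$ are $\gg1$ apart. The last sum is therefore $O(1)$, and it is negligible unless $|R_j(b-c)|\le P^\eps$ for some $c$.
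\end{proof}

For $2\le j<d$ and $1\le l\le n$, put
$$\Psi_l(x,h_1,\dots,h_{j-1})=\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_{e_l}F(x).$$

\begin{lem}\label{sub}
At an infinite place $v$, the part of a fixed bounded subset of $K_v^{jn}$ on which $\max_l|\Psi_l|\le t$ has volume $O(t^{[K_v:\mathbb R]\rho/d})$. The proportion of $\OO_\fp^{jn}$ on which all $\Psi_l\equiv0\pmod{\fp^e}$ is $O(N(\fp)^{-er\rho/d})$, uniformly in $\fp$ and $e$.
\end{lem}
\begin{proof}
The $\Psi_l$ are forms of degree $d-1$. On the diagonal $h_1=\dots=h_{j-1}=x$ they become a non-zero constant times $\nabla F(x)$. Their common zeros form a cone, which thus has codimension at least $\rho$.

If forms of degree $d-1$ define a variety of codimension at least $\rho$, then their ideal has log canonical threshold at least $\rho/(d-1)$; see \cite[\S3]{FEM}. Let $\kappa$ be less than this threshold, and let $\|\cdot\|$ be the normalised absolute value of a completion of $K$. A log resolution shows that $(\max_l\|\Psi_l\|)^{-\kappa}$ is locally integrable. At the primes where the resolution has good reduction, Denef's formula bounds the integral over $\OO_\fp^{jn}$ uniformly; see \cite{De}, and \cite{VZ} for ideals. Take $\kappa=\rho/d$ and apply Markov's inequality.
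\end{proof}

\begin{prop}\label{vdc}
Let $\alpha=\gamma+\beta$ with $\gamma\in K$, and let $2\le j<d$. Given non-zero ideals $\fa_1,\dots,\fa_j\subset\OO$ and positive vectors $R_1,\dots,R_j$, put
\begin{gather*}
\fg=\{z\in\OO:z\gamma\fa_1\cdots\fa_j\subset\fd^{-1}\},\qquad g=\max\big(1,|\beta|R_1\cdots R_jP^{d-j}\big),\\
G=N(\fg)N(g).
\end{gather*}
Suppose that $G$ exceeds a fixed positive power of $P$, and that
\begin{equation}\label{cond}
\fa_i\subset\fg,\qquad gR_i\ll P,\qquad N(R_i)\gg G^2N(\fa_i)\qquad(1\le i\le j).
\end{equation}
Then $T(\alpha)^{2^{j-1}}\ll G^{-r\rho/(2d)}$.
\end{prop}
\begin{proof}
We have $\Delta_{h_1}\cdots\Delta_{h_j}F(x)=\Psi\cdot h_j+E_0$, where $E_0$ has coefficients in $\OO$. Every monomial of $E_0$ involves each of the $h_i$, and has total degree at least $j+1$ in them. In the range \eqref{range} this gives $E_0\in\fg\fa_1\cdots\fa_j$, so $\gamma E_0\in\fd^{-1}$. As a polynomial in $h_j/R_j$, the term $\beta E_0$ has coefficients $O(g\max_iR_i/P)=O(1)$. The linear phase in \eqref{smooth} disappears, since $j\ge2$. Thus Lemma \ref{diff} applies with $b=\alpha\Psi$.

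For a tuple counted by $\Pi$ we have $|R_j\beta\Psi_l|\ll g$, and hence
$$N(\gamma\Psi_l-c_l)\ll\frac{P^\eps N(g)}{N(R_j)}\ll\frac{P^\eps}{G\,N(\fg\fa_j)} .$$
But $\gamma\Psi_l-c_l\in(\fg\fa_j\fd)^{-1}$, so it vanishes by \eqref{norm}. It follows that
\begin{equation}\label{two}
\Psi_l\in\fg\fa_1\cdots\fa_{j-1},\qquad \big|\Psi_l(x/P,h_1/R_1,\dots,h_{j-1}/R_{j-1})\big|\ll P^\eps/g .
\end{equation}

The first condition depends only on $x$ modulo $\fg$ and on $h_i$ modulo $\fg\fa_i$. At each $\fp\mid\fg$, divide $h_i$ by a generator of $\fa_i\OO_\fp$ and apply Lemma \ref{sub}. This shows that the condition holds for a proportion $O(P^\eps N(\fg)^{-r\rho/d})$ of the classes.

Now cut the ranges for $x$ and $h_i$ into cells of radii $P/g$ and $R_i/g$. On a cell, the second expression in \eqref{two} varies by $O(1/g)$. By Lemma \ref{sub}, the cells that contain a solution form a proportion $O(P^\eps N(g)^{-r\rho/d})$.

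By \eqref{cond} we have $N(P/g)\gg N(\fg)$ and $N(R_i/g)\gg N(\fg\fa_i)$. Lemma \ref{count} then shows that each class has, in each cell, at most a constant times the average number of points. Hence $\Pi\ll P^\eps G^{-r\rho/d}$, which suffices.
\end{proof}

\section{Minor arc estimate}\label{s3}
In this section $j=d-m$, which is even, and
$$U=P^{1/(2d)},\qquad L=P/U^2,\qquad \delta=P^{-m}U^{1/2-j}.$$
Note that $\delta\ge P^{-m-1/2}$. The next lemma uses the bilinear method familiar from approximation by smooth denominators over $\mathbb Q$; compare \cite{Ba}.

\begin{lem}\label{approx}
Suppose that $\alpha$ has no representation $\gamma+\beta$ with $H(\gamma,\beta)\le P^\ell$. Then there are non-zero $\lambda_1,\dots,\lambda_j\in\OO$ with $|\lambda_i|\le L$, and $c\in\fd^{-1}$, such that
$$\delta\le|\lambda_1\cdots\lambda_j\alpha-c|\le2\delta .$$
\end{lem}
\begin{proof}
Suppose not. Choose the $\lambda_i$ independently and uniformly from their range, and let $\Lambda$ be their product. Let $\phi\ge0$ be a non-zero smooth function on $V$ supported in $1\le|z|\le2$. Poisson summation gives
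$$0=\EE\sum_{c\in\fd^{-1}}\phi\big((\Lambda\alpha-c)/\delta\big)=\delta^r\sum_{\nu\in\OO}\widehat\phi(\delta\nu)\,\EE\,\psi(\nu\alpha\Lambda).$$
Here $\widehat\phi(0)>0$ and $\sum_\nu|\widehat\phi(\delta\nu)|\ll\delta^{-r}$. The terms outside $|\nu|\le P^{m+1}$ are negligible. So some $\nu\ne0$ with $|\nu|\le P^{m+1}$ satisfies $|\EE\,\psi(\nu\alpha\Lambda)|\gg\delta^r$.

Write $\Lambda=ab$, where $a$ and $b$ each contain $j/2$ of the factors, and put $A=L^{j/2}$. Then $|a|,|b|\le A$ and $A^2\ge P^{d-m-1}$. Each of $a$ and $b$ takes any given value with probability $O(P^\eps A^{-r})$. Indeed, that value has $O(P^\eps)$ ideal divisors, and each has $O(P^\eps)$ generators with $|\lambda|\le L$.

Let $\phi_1\ge0$ be smooth, compactly supported, and equal to $1$ for $|z|\le1$. By Cauchy's inequality,
$$\delta^{2r}\ll P^\eps A^{-r}\,\EE_{b,b'}\sum_{a\in\OO}\phi_1\big(a/(AP)\big)\psi\big(\nu\alpha a(b-b')\big).$$
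Let $\mathcal Z$ be the set of $z\in\OO$ with $|z|\le2A$ for which some $c\in\fd^{-1}$ satisfies $|\nu\alpha z-c|\le P^{-1/2}/A$. The inner sum is $O((AP)^r)$. By Poisson summation it is negligible unless $b-b'\in\mathcal Z$. Therefore
$$\#\mathcal Z\gg\delta^{2r}A^rP^{-r-\eps}\ge(AP^{-2m-3})^r,$$
which tends to infinity with $P$.

For two such pairs $(z,c)$ and $(z',c')$, the element $zc'-z'c$ lies in $\fd^{-1}$ and is $O(P^{-1/2})$, so it is zero. Thus $c/z$ takes a single value $\gamma'$ for all non-zero $z\in\mathcal Z$. Put $\beta'=\nu\alpha-\gamma'$ and $B'=\max(1,A^2|\beta'|)$. Every $z\in\mathcal Z$ lies in $\fq_{\gamma'}$ and satisfies $|z|\le2A/B'$. Lemma \ref{count} now gives
$$N(\fq_{\gamma'})N(B')\ll P^{2m+3}.$$
Since $\nu\fq_{\gamma'}\subset\fq_{\gamma'/\nu}$, we obtain
$$H(\gamma'/\nu,\beta'/\nu)\le N(\fq_{\gamma'})\,N\big(\max(|\nu|,P^d|\beta'|)\big)\le P^{m+1}N(\fq_{\gamma'})N(B')\ll P^{\ell-1}.$$
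This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}\,(i)]
Take $\lambda_i$ and $c$ from Lemma \ref{approx}. Apply Proposition \ref{vdc} with
$$\gamma=c/(\lambda_1\cdots\lambda_j),\qquad \fa_i=\lambda_i\OO,\qquad R_i=U|\lambda_i| .$$
Then $\fg=\OO$ and $g\asymp\delta U^jP^m=U^{1/2}$, so $G\asymp P^{1/(4d)}$. We have $gR_i\ll U^{3/2}L\le P$ and $N(R_i)/N(\fa_i)=U\gg G^2$, so \eqref{cond} holds. By \eqref{rho},
$$T(\alpha)\ll P^{-r\rho/(4d^22^j)}\le P^{-2rd}.$$
The claim follows from \eqref{smooth}.
\end{proof}

\section{Shifts along a subspace}\label{s4}
For an $n\times w$ matrix $W$, write
$$F(x+Wt)=\sum_{|a|\le d}t^aF_a(x).$$
Here $a$ runs over multi-indices of length $w$, and $|a|$ is the sum of the entries. There are $M$ terms, and $F_a$ is a form of degree $d-|a|$.

\begin{lem}\label{generic}
There is an integer matrix $W$ with the following property. For $2\le j<d$, the tuples $(h_1,\dots,h_{j-1})$ at which the matrix
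\begin{equation}\label{matrix}
\big(\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_{e_l}F_a\big)_{|a|=d-j,\ 1\le l\le n}
\end{equation}
has dependent rows lie in a variety of codimension at least $\rho-M$.
\end{lem}
\begin{proof}
We work over $\overline K$. For a fixed non-zero vector $(c_a)$, the equations
$$\sum_ac_a\,\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_{e_l}F_a=0\qquad(1\le l\le n)$$
define a cone in the variables $(W,h_1,\dots,h_{j-1})$. Choose $\lambda=(\lambda_1,\dots,\lambda_w)$ with $\sum_ac_a\lambda^a/a!\ne0$. On the linear subspace given by $W=(\lambda_1y,\dots,\lambda_wy)$ and $h_i=y$, the equations become $\nabla F(y)=0$. So the cone has codimension at least $\rho$.

As $(c_a)$ varies over a projective space of dimension less than $M$, the union of these cones is closed and has codimension at least $\rho-M$. The same bound holds in the fibre over a generic $W$. Integer matrices are Zariski dense, so one of them works for all $j$.
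\end{proof}

We fix such a matrix $W$. The next lemma is Birch's argument \cite{Bi}, applied one degree at a time as in \cite{BHB}.

\begin{lem}\label{low}
Let $\fq\subset\OO$ be an ideal with $N(\fq)\le P^\ell$, and let $\gamma_a\in(\fq\fd)^{-1}$ for $u\le|a|\le d$. Let $\omega$ be admissible. Suppose that $Z$ exceeds a fixed positive power of $P$ and that $Z^{4d^2M}\le P$. Then either
$$P^{-rn}\sum_x\omega(x/P)\,\psi\Big(\sum_{|a|\ge u}\gamma_aF_a(x)\Big)\ll Z^{-r(\rho-M)/2^{d-u}},$$
or there is a non-zero $q\in\OO$ with $|q|\ll Z^{d^2M}$ such that $q\gamma_a\in\fd^{-1}$ for $u\le|a|\le2D$.
\end{lem}
\begin{proof}
Let $j$ decrease from $d-u$ to $d-2D$. Suppose that we already have $q\ne0$ with $|q|\ll Z^{dM(d-u-j)}$ and $q\gamma_a\in\fd^{-1}$ for $u\le|a|<d-j$. At the start we take $q=1$.

Apply Lemma \ref{diff} with $\fa_1=q\OO$ and $R_1=|q|P^{1/2}$, with $\fa_i=\OO$ for $i>1$, with $R_i=P^{1/2}$ for $1<i<j$, and with $R_j=P^{3/4}$. Write the first shift as $qh_1$. The terms of degree greater than $j$ then contribute elements of $\fd^{-1}$, and those of degree less than $j$ vanish. So we may take $E=0$ and
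$$b_l=q\sum_{|a|=d-j}\gamma_a\,\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_{e_l}F_a .$$

Identify $\OO^n$ with $\mathbb Z^{rn}$. Then $\Gamma(h_1,\dots,h_j)=\Tr(b\cdot h_j)$ is a real symmetric multilinear form. Let $\mathcal M(X,\theta)$ count the tuples $(h_1,\dots,h_{j-1})$ with coordinates less than $X$ in modulus such that $\Gamma(h_1,\dots,h_{j-1},e)$ is within $\theta$ of an integer for every basis vector $e$. For a suitable $X\asymp P^{1/2}$ we have $\mathcal M(X,X^{-1})\gg\Pi X^{rn(j-1)}$. Davenport's shrinking lemma \cite[Lemma 12.6]{Da}, applied to each $h_i$ in turn, gives
$$\mathcal M(Z,Z^{j-1}X^{-j})\gg(Z/X)^{rn(j-1)}\mathcal M(X,X^{-1})\gg\Pi Z^{rn(j-1)} .$$

For a tuple counted on the left, each $b_l$ lies in $(\fq\fd)^{-1}$ and is within $O(P^{1-j/2})$ of $\fd^{-1}$. Since $j\ge2\ell+3$, it follows from \eqref{norm} that $b_l\in\fd^{-1}$.

If the rows of \eqref{matrix} are dependent for all these tuples, then Lemma \ref{generic} gives $\Pi\ll Z^{-r(\rho-M)}$, and the first alternative holds. Otherwise some tuple gives a non-zero maximal minor $q'\in\OO$ with $|q'|\ll Z^{dM}$. By Cramer's rule, $qq'\gamma_a\in\fd^{-1}$ for $|a|=d-j$. We replace $q$ by $qq'$ and continue.
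\end{proof}

Given vectors $t_1,\dots,t_{2s}$ of length $w$, put
$$\sigma_a=\sum_{i=1}^s(t_i^a-t_{s+i}^a).$$
We need a mean value estimate for the system $\sigma_a=0$ over a field. Similar uses of Hilbert functions occur in \cite{BHL} and \cite{NW}.

\begin{lem}\label{mean}
Let $\mathcal T$ be a finite non-empty subset of a field, and choose $t_1,\dots,t_{2s}$ independently and uniformly from $\mathcal T^w$. The probability that $\sigma_a=0$ for all $|a|\le2D$ is $O_d((\#\mathcal T)^{-\tau s})$.
\end{lem}
\begin{proof}
Put $\mathbf v(t)=(t^a)_{|a|\le D}$. Given a subspace of dimension at most $s$, let $\mathcal A$ be the set of $t\in\mathcal T^w$ for which $\mathbf v(t)$ lies in it. We claim that
\begin{equation}\label{flat}
\#\mathcal A\ll_d(\#\mathcal T)^{w-\tau}.
\end{equation}
Fix a monomial order. The standard monomials of the ideal of $\mathcal A$ form a basis of the functions on $\mathcal A$. They are closed under taking divisors, and their exponents are less than $\#\mathcal T$. At most $s$ of them have degree at most $D$. By \eqref{binom}, none of them can have $w-\tau$ exponents that are all at least $D$. Counting the remaining monomials gives \eqref{flat}.

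Let $A$ be the matrix with rows $\mathbf v(t_1),\dots,\mathbf v(t_{2s})$, and let $J$ be diagonal with $s$ entries $1$ followed by $s$ entries $-1$. The entries of $A^{\mathsf T}JA$ are the numbers $\sigma_{a+a'}$. If they all vanish, the column space of $A$ lies in its own orthogonal complement with respect to $J$. Hence $\operatorname{rank}A\le s$. At least $s$ rows then lie in the span of the earlier rows, and that span has dimension at most $s$. Choose $s$ such positions, reveal the $t_i$ in order, and apply \eqref{flat} at each chosen position.
\end{proof}

\section{The intermediate arcs}\label{s5}
We now prove Theorem \ref{weyl}\,(ii). Write
$$\fq=\fq_\gamma,\qquad B=\max(1,P^d|\beta|),\qquad H=N(\fq)N(B),\qquad Y=H^{1/(2k)} .$$
Then $P^{\eta/(2k)}\le Y\le P^{1/8}$. In view of \eqref{smooth}, it is enough to prove that
\begin{equation}\label{goal}
T(\alpha)\ll Y^{-(6k+1)r}.
\end{equation}
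Let $\fr$ be the product of the primes dividing $\fq$. The next two propositions cover the possible sizes of $\fr$.

\begin{prop}
If $N(\fr)\le Y$, then \eqref{goal} holds.
\end{prop}
\begin{proof}
Take $j=k-1$. For each $\fp^e\,\|\,\fq$, write $e=\lfloor e/k\rfloor+f_1+\dots+f_j$, where each $f_i$ is $\lfloor e/k\rfloor$ or $\lceil e/k\rceil$. Put $\fa_i=\prod\fp^{f_i}$ and $R_i=PB^{-1/k}$. In the notation of Proposition \ref{vdc},
$$\fg=\prod\fp^{\lfloor e/k\rfloor},\qquad g=B^{1/k},\qquad Y\le Y^2/N(\fr)\le G\le Y^2 .$$
We have $\fa_i\subset\fg$ and $gR_i=P$. Also
$$N(R_i)/N(\fa_i)\ge P/(Y^2N(\fr))\ge Y^5\ge G^2 .$$
Proposition \ref{vdc} and \eqref{rho} now give $T(\alpha)\ll Y^{-r\rho/(2d2^k)}\le Y^{-7kr}$.
\end{proof}

\begin{prop}
If $N(\fr)>Y$, then \eqref{goal} holds.
\end{prop}
\begin{proof}
We first choose the shifts. There is a divisor $\fl$ of $\fr$ with $N(\fl)>Y$ that is prime if $N(\fl)>Y^2$. To find it, take a prime factor of norm greater than $Y$ if there is one, and otherwise multiply prime factors until the norm first exceeds $Y$. Put
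$$R=C_0Y^2\big(N(B)/B\big)^{1/u}.$$
Since $N(B)\le P^\ell$ and $u\ge2\ell$, we have
\begin{equation}\label{R}
N(R)=C_0Y^2,\qquad R\ll PB^{-1/u}.
\end{equation}

If $N(\fl)\le Y^2$, let $\mathcal T\subset\OO$ be a complete set of residues modulo $\fl$ in the region $|t|\le R$; this exists by Lemma \ref{count}. Otherwise let $\mathcal T$ consist of the $t\in\OO$ with $|t|\le R/(2C_0)$. There are $\gg Y^{2r}$ of these, and they are distinct modulo $\fl$ by \eqref{norm}.

In both cases, the reductions of a uniform element of $\mathcal T$ modulo the primes $\fp\mid\fl$ are independent, and each is uniform on a set $\mathcal T_\fp$. Moreover, for every non-zero $q\in\OO$ with $N(q)\le Y^{1/2}$,
\begin{equation}\label{large}
\prod_{\fp\mid\fl,\ \fp\nmid q}\#\mathcal T_\fp\gg Y^{r/2}.
\end{equation}

Next we take a moment. Fix $\xi$, and let $f(x)=\omega_0(x/P)\psi(\alpha F(x)+\xi\cdot x)$. Shifting $x$ by $Wt$ and using H\"older's inequality gives
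$$\Big|P^{-rn}\sum_xf(x)\Big|^{2s}\ll P^{-rn}\sum_x\Big|\EE_{t_1,\dots,t_s\in\mathcal T^w}\prod_{i\le s}f(x+Wt_i)\Big|^2 .$$
Sort the inner average by the values of $\sum_it_i^a$ for $|a|<u$. By Lemma \ref{count} and \eqref{R}, each of these sums takes $O(Y^{2ru})$ values. So there are $O(Y^{rs})$ classes in all. We apply Cauchy's inequality over the classes and expand the square. The result is
\begin{equation}\label{moment}
\Big|P^{-rn}\sum_xf(x)\Big|^{2s}\ll Y^{rs}\,\EE_{t_1,\dots,t_{2s}}\Big[\mathbf 1\{\sigma_a=0\text{ for }|a|<u\}\,|\Theta|\Big],
\end{equation}
where
$$\Theta=P^{-rn}\sum_x\prod_{i\le s}f(x+Wt_i)\overline{f(x+Wt_{s+i})} .$$

Suppose that $\sigma_a=0$ for $|a|<u$. The terms involving $\xi$ then cancel, and the phase in $\Theta$ is $\alpha\sum_{|a|\ge u}\sigma_aF_a(x)$. By \eqref{R},
$$|\beta\sigma_a|P^{d-|a|}\ll B^{1-|a|/u}\le1\qquad(|a|\ge u).$$
The part of the phase that involves $\beta$ can therefore be absorbed into an admissible weight. Apply Lemma \ref{low} with $\gamma_a=\gamma\sigma_a$ and $Z=Y^{1/(4d^2M)}$.

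In the first alternative we have $\Theta\ll Y^{-r\tau s/2}$, by \eqref{rho} and the bound $\tau s\le d^2M$.

In the second alternative there is $q\ne0$ with $|q|\ll Y^{1/4}$ and $q\sigma_a\in\fq$ for all $|a|\le2D$. So these $\sigma_a$ vanish modulo every prime $\fp\mid\fl$ with $\fp\nmid q$. There are $O(Y^\eps)$ possibilities for this set of primes. For each of them, Lemma \ref{mean}, independence and \eqref{large} bound the probability by $O(Y^{-r\tau s/2+\eps})$.

Since $\Theta\ll1$ in all cases, \eqref{moment} gives
$$T(\alpha)\ll Y^{r/2-r\tau/4+\eps}.$$
As $\tau=25k$ and $k\ge20$, this implies \eqref{goal}.
\end{proof}

\section{The asymptotic formula for $\mathcal N(P)$}\label{s6}
We normalise the measure for $x$ so that $\OO^n$ has covolume $1$, and the measure for $\alpha$ so that $\fd^{-1}$ has covolume $1$. Then
$$\mathcal N(P)=P^{rn}\int_{V/\fd^{-1}}S(\alpha)\,d\alpha .$$
Define
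$$\mathcal S(\gamma)=\EE_{x\bmod\mu\fq_\gamma}\Big[\mathbf 1\{x\equiv x_0\ (\mathrm{mod}\ \mu)\}\,\psi(\gamma F(x))\Big],\qquad I(\zeta)=\int_{\mathfrak B}\psi(\zeta F(x))\,dx .$$

\begin{lem}\label{major}
One has
\begin{equation}\label{SI}
S(\gamma+\beta)=\mathcal S(\gamma)I(P^d\beta)+O\big(H(\gamma,\beta)^r/P\big).
\end{equation}
Moreover $\mathcal S(\gamma)\ll N(\fq_\gamma)^{-3r}$ and $I(\zeta)\ll N(\max(1,|\zeta|))^{-3r}$.
\end{lem}
\begin{proof}
By Lemma \ref{count}, the lattice $\mu\fq_\gamma$ has a fundamental domain of diameter $O(N(\fq_\gamma))$. Tile $V^n$ accordingly, and put $B=\max(1,P^d|\beta|)$. On a tile, $\psi(\beta F)$ varies by $O(N(\fq_\gamma)\max_vB_v/P)$. The tiles that meet the boundary of $P\mathfrak B$ contribute $O(N(\fq_\gamma)/P)$. Since $\max_vB_v\le N(B)^r$, this proves \eqref{SI}.

For the other two bounds we may suppose that the norm in question, say $H$, is large. Take $P=H^{10r}$. Apply \eqref{SI} and Theorem \ref{weyl}\,(ii), first at $\alpha=\gamma$ and then at $\alpha=\zeta P^{-d}$. The bounds follow, because $I(0)$ and $\mathcal S(0)$ are positive constants.
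\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are $O(Q^r)$ ideals $\fq$ with $N(\fq)\le Q$. Each equals $\fq_\gamma$ for at most $N(\fq)^r$ classes $\gamma\in K/\fd^{-1}$. The set of $\zeta$ with $N(\max(1,|\zeta|))\le X$ has volume $O(X^{r+\eps})$. Hence
\begin{equation}\label{meas}
\sum_{\gamma\in K/\fd^{-1}}\operatorname{vol}\{\beta:H(\gamma,\beta)\le Q\}\ll Q^{2r+\eps}P^{-rd}.
\end{equation}
The same counts and Lemma \ref{major} show that
$$\mathfrak S=\sum_{\gamma\in K/\fd^{-1}}\mathcal S(\gamma)\qquad\text{and}\qquad\mathfrak J=\int_VI(\zeta)\,d\zeta$$
converge absolutely.

Now put $Q=P^{1/(10r)}$. Let $\mathfrak M$ be the set of $\alpha\in V/\fd^{-1}$ that have a representation with $H(\gamma,\beta)\le Q$. This representation is unique, with $\gamma$ taken modulo $\fd^{-1}$. Indeed, for two of them, $\beta-\beta'$ lies in $(\fq_\gamma\fq_{\gamma'}\fd)^{-1}$ and is $O(Q^rP^{-d})$, so it vanishes by \eqref{norm}.

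By Theorem \ref{weyl}, \eqref{meas} and a dyadic decomposition, the integral of $|S(\alpha)|$ outside $\mathfrak M$ is
$$\ll P^{-rd-1}+P^{-rd}Q^{-r+\eps}.$$
On $\mathfrak M$ we insert \eqref{SI}, with a total error $O(P^{-rd-1}Q^{3r+\eps})$. By Lemma \ref{major} and \eqref{meas}, removing the restriction $H(\gamma,\beta)\le Q$ from the main term costs $O(P^{-rd}Q^{-r+\eps})$. Since $Q^r=P^{1/10}$, the asymptotic formula follows.

By the Chinese remainder theorem and orthogonality, $\mathfrak S$ is the absolutely convergent product of the $\fp$-adic densities of solutions. Under the stated hypothesis, each density is positive by Hensel's lemma. Since $I$ is integrable, the image of Lebesgue measure on $\mathfrak B$ under $F$ has a continuous density, whose value at $0$ is $\mathfrak J$. By the implicit function theorem, this value is positive when $\mathfrak B$ has a non-singular zero in its interior.
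\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
Suppose that a non-singular zero is given at every place, and that we wish to approximate finitely many of them. Rescale the zeros at the finite places to be integral. Choose $\mu$ divisible by high powers of the prescribed primes, and choose $x_0$ congruent modulo $\mu$ to the given zero at each $\fp\mid\mu$. Let $\mathfrak B$ be a small box centred at the zeros given at the infinite places. By Theorem \ref{main}, $\mathcal N(P)>0$ for large $P$. Any solution that it counts gives a smooth $K$-point close to the prescribed points.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number theory and analysis}, de Gruyter, 2004.
\bibitem{Ba} R. C. Baker, \emph{Diophantine approximation with smooth numbers}, Ramanujan J. 61 (2023).
\bibitem{BHL} I. Ben-Eliezer, R. Hod and S. Lovett, \emph{Random low-degree polynomials are hard to approximate}, Comput. Complexity 21 (2012).
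\bibitem{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A 265 (1962).
\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. 19 (2017).
\bibitem{BP} T. D. Browning and S. M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. 731 (2017).
\bibitem{BV} T. D. Browning and P. Vishe, \emph{Cubic hypersurfaces and a version of the circle method for number fields}, Duke Math. J. 163 (2014).
\bibitem{Da} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.
\bibitem{FEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Bounds for log canonical thresholds with applications to birational rigidity}, Math. Res. Lett. 10 (2003).
\bibitem{De} J. Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. 109 (1987).
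\bibitem{DW1} Y. Diao and L. Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.
\bibitem{DW2} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.
\bibitem{FM} C. Frei and M. Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika 63 (2017).
\bibitem{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.
\bibitem{HB1} D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces}, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).
\bibitem{HB2} D. R. Heath-Brown, \emph{Bounds for the cubic Weyl sum}, J. Math. Sci. 171 (2010).
\bibitem{NW} Z. Nie and A. Y. Wang, \emph{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}, J. Combin. Theory Ser. A 134 (2015).
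\bibitem{Sk} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. 106 (1997).
\bibitem{VZ} W. Veys and W. A. Z\'u\~niga-Galindo, \emph{Zeta functions for analytic mappings, log-principalization of ideals, and Newton polyhedra}, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}
\end{document}
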